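\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\title{Bubbling instantons, Cayley submanifolds\\ and harmonic spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The adiabatic limit relating $Spin(7)$-instantons to generalized harmonic spinors is shown to exist. If instantons bubble along a smooth closed Cayley submanifold and their limit is smooth, then a subsequence, dilated in the normal directions, converges to a nonzero weak harmonic spinor with values in the Uhlenbeck space of centred framed instantons. The multiplicity is arbitrary and no unobstructedness is assumed. The spinor is smooth on a dense open set. For $SU(2)$ and multiplicity one it is a $\mathbb Z/2$ harmonic spinor in the sense of Taubes. The same holds for $G_2$-instantons. This proves the necessary condition for bubbling predicted by Donaldson and Segal, with singular Fueter sections allowed.
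\end{abstract}

\section{Introduction}

A basic difficulty in the higher dimensional gauge theory of Donaldson and Thomas~\cite{DT} is the lack of compactness. By the work of Tian~\cite{Ti}, a sequence of $Spin(7)$-instantons can concentrate along a Cayley cycle, with four-dimensional instantons bubbling off in the normal directions.

Haydys~\cite[Section~4.2]{H1} found the equation which should govern these bubbles. He identified the instanton equation on the total space of a spinor bundle with a Taubes--Pidstrygach system. Shrinking the fibres introduces a parameter, and when this parameter is put equal to zero the solutions correspond to harmonic spinors (Fueter sections) with values in the moduli space of framed instantons on $\R^4$. The limit in~\cite{H1} is formal. Donaldson and Segal~\cite[Section~6]{DS} predicted that instantons can bubble along a smooth calibrated submanifold only if it carries such a spinor.

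In the opposite direction, Walpuski~\cite{W1,W2} constructed bubbling instantons from unobstructed Fueter sections. Necessity is recorded as unproved in~\cite{H2}. As far as I know it has been checked only in special families, such as the symmetric ones in~\cite{CO}. The adiabatic limit on a product of two compact hyperK\"ahler surfaces, where the scale is prescribed, was studied by Chen~\cite{Ch}. The closest result is a recent theorem of Li~\cite{L2} for a different equation. From $SU(2)$ monopoles of large mass on $G_2$ and Calabi--Yau manifolds he extracts, under a topological hypothesis, a $W^{1,2}$ Fueter section or a multivalued harmonic form.

Here we prove necessity for instantons. Let $A_i$ be instantons of bounded energy which bubble along a closed Cayley submanifold $X$ and converge away from $X$ to a connection that is smooth across $X$. Theorem~\ref{Thm_Main}, our main result, provides submanifolds $X_i\to X$ and scales $\e_i\to0$ such that a subsequence, dilated by $1/\e_i$ about $X_i$, converges on almost every normal fibre. The limit is a centred and \emph{nonzero} weak harmonic spinor. It is a classical harmonic spinor on a dense open set (Theorem~\ref{Thm_Reg}). In multiplicity one it is continuous, and smooth wherever it is nonzero (Theorem~\ref{Thm_One}). The structure group is any compact simple group, the $Spin(7)$-structure may depend on $i$, and both $X$ and the limiting instanton may be obstructed. The limiting Cayley form has to be closed only at the points of $X$, so the spinor bundles of~\cite{H1} are included.

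Our proof shares with~\cite{L2} the scheme of Almgren's blow-up: an optimal reference submanifold, a reverse Poincar\'e inequality, and a continuity equation coming from a closed form. Unlike monopoles, instantons have no preferred size, so the main issue is to find a scale at which the limit exists and does not vanish. This is settled by a sharp curvature estimate in the neck (Proposition~\ref{Prop_Neck}) and a height bound in the spirit of Allard~\cite{Al} (Proposition~\ref{Prop_Height}).

\medskip

Section~\ref{Sect_Flat} explains the idea in flat space, and Section~\ref{Sect_Prel} collects the geometric background. The limit is constructed in Section~\ref{Sect_Main} and its regularity is studied in Section~\ref{Sect_Reg}. Section~\ref{Sect_Concl} treats $G_2$-instantons and lists what remains open.

\section{The flat model}\label{Sect_Flat}

This section serves only as motivation. Write $\R^8=\R^4_x\times\R^4_y$, $r=|y|$, and split the curvature of an instanton as $F=F^{2,0}+F^{1,1}+F^{0,2}$. After a dilation of $y$ by $1/\e$ the instanton equation reads
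\[
\cC F^{1,1}=0,\qquad F^{0,2}_+=\e^2F^{2,0}_+,
\]
where $\cC$ is Clifford multiplication. To let $\e\to0$ we need an $L^2$ bound for $F^{1,1}$, and we must prevent the energy from collapsing onto $\{y=0\}$.

Both come from the divergence-free tensor used by Price~\cite{Pr},
\begin{equation}\label{Eq_S}
S(v,w)=|F|^2\langle v,w\rangle-2\langle\imath_vF,\imath_wF\rangle .
\end{equation}
Testing it against $\psi y-\frac12r^2\nabla\psi$ before the dilation, one finds
\[
\int\psi\bigl(2|F^{1,1}|^2+4|F^{2,0}|^2\bigr)=\frac12\int r^2\langle S,\nabla^2\psi\rangle .
\]
If $\psi$ is a cut-off function, this bounds $F^{1,1}$ by the second moment of the energy. If $\psi=(|x|^2+|y|^2+\e^2)^{-1}$, it is a mean value inequality for that moment.

The second moment of bubbles of size $\e$ has order $\e^2$, while the background curvature has order one. We must therefore cut off at $r\sim\sqrt\e$, and we need $F$ to be bounded there. This is why both exponents in the neck estimate $|F|\le C(1+\e^2r^{-4})$ matter.

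\section{Preliminaries}\label{Sect_Prel}

Throughout, $G$ is a compact connected simple Lie group. The invariant scalar product on its Lie algebra is normalized so that an instanton of charge $l$ on $\R^4$ has energy $8\pi^2l$. The letters $c,C$ denote positive constants independent of the index $i$, and $\Delta=\operatorname{div}\operatorname{grad}$ on functions.

\subsection{Spin(7)-structures on vector bundles}\label{Sub_Model}

Let $X$ be a closed oriented Riemannian four-manifold. Let $\rho\colon N\to X$ be an oriented Euclidean bundle of rank four with a metric connection and a parallel oriented isometry $\Lambda^2_+TX\cong\Lambda^2_+N$. Locally this gives quaternionic structures $(J_j)$ on $TX$ and $(I_j)$ on $N$, with 2-forms $\om_j$ and $\mu_j$. Using the splitting $TN=\mathcal H\oplus\mathcal V=\rho^*(TX\oplus N)$, put
\[
\Om=\vol_{\mathcal H}+\vol_{\mathcal V}-\sum\om_j\wedge\mu_j .
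\]
For the spinor bundle this is the Cayley form of~\cite{H1}, up to orientation conventions. Let $y$ be the tautological vertical vector field and $r=|y|$. The pull-back connection $\nabla$ on $TN$ preserves $\Om$ and the metric, its torsion is $O(r)$, and $\nabla y$ is the projection $\Pi$ onto $\mathcal V$. In particular $d\Om=O(r)$.

For a 2-form $F$ put $F^+=\frac14(F+*(\Om\wedge F))$. An \emph{instanton} for a $Spin(7)$-structure is a connection whose curvature satisfies $F^+=0$. For $L\in\mathrm{Hom}(TX,N)$ let
\[
\cC L=\tfrac14\Bigl(L-\sum I_jLJ_j\Bigr)
\]
be its $\mathbb H$-linear part; the same formula is used for other quaternionic targets. The two components of $F^+$ are $\cC F^{1,1}$ and $F^{2,0}_+-F^{0,2}_+$, up to constant factors~\cite[Section~3.2]{H1}. Subscripts $\pm$ refer to four-dimensional self-duality. We write
\[
f=F^{0,2},\qquad T=|F|^2-|f_-|^2 .
\]

\begin{lem}\label{Lem_Virial}
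Let $F$ be the curvature of any connection, and let $\chi,\psi\ge0$ be smooth functions on $N$, with $\chi$ compactly supported. Then, with $S$ as in~\eqref{Eq_S},
\begin{equation}\label{Eq_Virial}
\begin{aligned}
c\int\chi\psi\,T\le{}&\int\chi r^2\langle S,\nabla^2\psi\rangle
+C\int(r\chi+|d\chi|)\bigl(r\psi+r^2|d\psi|\bigr)|F|^2\\
&+C\int\chi\Bigl(\psi|F^+|^2+\bigl(r|d\psi|+r^2|\nabla^2\psi|\bigr)|F^+||F|\Bigr).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The form $\vartheta=-\langle F\wedge F\rangle$ is closed, and $\vartheta\wedge\Om=(|F|^2-4|F^+|^2)\vol$. For an endomorphism $L$ put $L\cdot\Om=\frac d{ds}\big|_{0}(e^{sL})^*\Om$. Apply the last identity to $(e^{-sL})^*F$, pull back by $e^{sL}$ and differentiate. This gives
\begin{equation}\label{Eq_L}
*(\vartheta\wedge L\cdot\Om)=\langle S,L\rangle+O(|L||F^+||F|).
\end{equation}
For $L=\Pi$ we have $\Pi\cdot\Om=2(\Om-\vol_{\mathcal H}+\vol_{\mathcal V})$, and so
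\begin{equation}\label{Eq_Pi}
*(\vartheta\wedge\Pi\cdot\Om)=2|F^{1,1}|^2+4|f_+|^2+4|F^{2,0}_-|^2-8|F^+|^2\ge cT-C|F^+|^2 .
\end{equation}
Let $Y=\psi y-\frac12r^2\nabla\psi$. Then $\int\vartheta\wedge d\,\imath_{\chi Y}\Om=0$ and $d\,\imath_{\chi Y}\Om=\chi(\nabla Y)\cdot\Om+O((r\chi+|d\chi|)|Y|)$. Moreover, $\nabla Y$ is the sum of $\psi\Pi$, of $-\frac12r^2\nabla^2\psi$, and of a skew endomorphism of size $O(r|d\psi|)$. Use~\eqref{Eq_Pi} for the first summand and~\eqref{Eq_L} for the other two, noting that $S$ is symmetric.
\end{proof}

\subsection{Almost Cayley submanifolds}\label{Sub_Cayley}

Let $\Phi$ be a $Spin(7)$-structure on $W^8$ and let $X\subset W$ be a closed connected embedded Cayley submanifold. Assume that $d\Phi$ vanishes at the points of $X$; equivalently, the Levi-Civita derivative of $\Phi$ vanishes there. The second fundamental form contributes only terms of type $(3,1)$ and $(1,3)$ to this derivative. Hence the normal bundle $N$ with its normal connection is as in Section~\ref{Sub_Model}.

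In frames parallel along normal geodesics, $\Phi$ is constant up to $O(r^2)$. By the Jacobi equation the differential of the normal exponential map is $1+\Sigma_y+O(r^2)$, where $\Sigma_y\in\mathrm{End}(\mathcal H)$ is, up to sign, the shape operator. Thus
\begin{equation}\label{Eq_Fermi}
\exp^*\Phi=(1+\Sigma_y)^*\Om+O(r^2).
\end{equation}

Let $\Phi'$ be close to $\Phi$ and let $X'$ be the graph of a small $n\in\Gamma(N)$. Identify $X'$ with $X$, and identify its normal bundle isometrically with $N$ by parallel transport, projection and polar decomposition. The Cayley planes form a submanifold of the Grassmannian, whose normal space at $T_xX$ is $\operatorname{im}\cC$. Let $t\in\mathrm{Hom}(TX,N)$ be the shortest element such that $\exp(t-t^*)$ rotates $TX'$ to a $\Phi'$-Cayley plane. Then $|t|\le C|\cC t|$. By~\eqref{Eq_Fermi} the linearization of $n\mapsto\cC t$ at $(\Phi,0)$ is $-D$, where $D=\cC\nabla$ is McLean's Dirac operator~\cite{Mc}.

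The implicit function theorem and elliptic regularity give sections $n(\Phi',v)$, depending smoothly on $\Phi'$ and on small $v\in\ker D$, such that
\begin{equation}\label{Eq_Kur}
\cC t\in(\operatorname{im}D)^\perp,\qquad n(\Phi,0)=0,\qquad\partial_vn(\Phi,0)=\mathrm{id}.
\end{equation}
The space $(\operatorname{im}D)^\perp\subset\Gamma(\operatorname{im}\cC)$ is finite dimensional.

Now let $\Phi_i\to\Phi$ in $C^\infty$. Write $X_i(v)$ for the graph of $n(\Phi_i,v)$ and $t_i(v)$ for its tilt. Given $v_i\to0$, put $X_i=X_i(v_i)$ and $t_i=t_i(v_i)$. Use the normal exponential map of $X_i$ to view $\Phi_i$ as a form on a fixed disc bundle in $N$; then $r$ is the distance to $X_i$. For the form $\exp(t_i-t_i^*)^*\Phi_i$ the tangent planes of $X_i$ are Cayley, so this form defines an isometry $\Lambda^2_+TX_i\cong\Lambda^2_+N$. Change the $\Lambda^2_+$-part of the normal connection to make this isometry parallel. We obtain model forms $\Om_i\to\Om$. Types of forms, $F^+$ and $T$ will refer to $\Om_i$.

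\begin{lem}\label{Lem_Error}
There are $\eta_i\to0$ such that, if $|t_i|\le\e\le1$, the curvature of a $\Phi_i$-instanton satisfies
\begin{align}
|F^+|&\le C(r+\e)|F|,\label{Eq_Err1}\\
|(F+\imath_{t_i}f)^+|&\le C(r+\e)\bigl(T^{1/2}+(r+\e+\eta_i)|F|\bigr).\label{Eq_Err2}
\end{align}
Here $\imath_tf$ is the $(1,1)$-form $(v,w)\mapsto f(tv,w)$.
\end{lem}

\begin{proof}
Put $Q=\exp(t_i-t_i^*)(1+\Sigma_y)^{-1}$. The form $Q^*\Phi_i-\Om_i$ vanishes on the zero section, and by~\eqref{Eq_Fermi} it converges smoothly to a form which is $O(r^2)$. Hence $|(Q^*F)^+|\le Cr(r+\eta_i)|F|$ with $\eta_i\to0$. Now expand $Q^*F$ to first order, using $\Sigma_y\cdot f=0$ and $(t-t^*)\cdot f=\imath_tf$.
\end{proof}

\subsection{Ideal instantons and weak harmonic spinors}\label{Sub_Ideal}

\paragraph{The target.} Let $\cM_l$ be the manifold of instantons of charge $l$ on $\R^4$, framed at infinity. Transporting the framing along rays, we represent each point of $\cM_l$ by a unique connection form $a$ on $\R^4\setminus0$. It satisfies
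\begin{equation}\label{Eq_Radial}
a(y)=-\int_1^\infty s\,\imath_yF_a(sy)\,ds .
\end{equation}
The tangent space $T_a\cM_l$ consists of the $L^2$ solutions of $d_a^*h=0=d_a^+h$ and is preserved by the $I_j$; see~\cite[Section~3]{W1}. The variation of the form $a$ in the direction $h$ is $h+d_a\beta$, where $\beta=\int_r^\infty h(\partial_r)\,dr$. Hardy's inequality gives
\begin{equation}\label{Eq_Hardy}
\|a\|_{L^2}\le\|rF_a\|_{L^2},\qquad\|\beta/r\|_{L^2}\le\|h\|_{L^2},
\end{equation}
the second for every 1-form $h$.

An \emph{ideal instanton} of charge $k$ is a pair $(a,\nu)$, where $a\in\cM_l$ and
\[
\nu=|F_a|^2dy+8\pi^2\sum_{j=1}^nk_j\delta_{y_j},\qquad l+\sum k_j=k,
\]
with distinct points $y_j$ and positive integers $k_j$. Ideal instantons form the Uhlenbeck space $\bar\cM_k$. Convergence means convergence of $a$ in $L^2_{loc}(\R^4\setminus0)$ and weak convergence of $\nu$. Fixing $l$ and $k_1,\dots,k_n$ gives a \emph{stratum}, which is locally the hyperK\"ahler manifold $\cM_l\times(\R^4)^n$. The centre and the second moment are
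\[
z=\frac1{8\pi^2k}\int y\,d\nu,\qquad m=\int r^2d\nu .
\]
Dilations make $\bar\cM_k$ a cone, and $m$ vanishes only at its vertex. We call an element \emph{centred} if $z=0$, and \emph{zero} if it is the vertex.

\begin{lem}\label{Lem_Fibre}
Consider smooth connections on balls $B_{R_i}\subset\R^4$, $R_i\to\infty$, with curvatures $f_i$ bounded in $L^2$. Assume $\|(f_i)_+\|_{L^2}\to0$ and $|f_i|\le Cr^{-4}$ outside a fixed ball. Let $a_i$ be their connection forms in trivializations over $B_{R_i}\setminus0$ with $a_i(\partial_r)=0$ and $\sup_{r=R_i}r|a_i|\to0$. Then a subsequence of $(a_i,|f_i|^2dy)$ converges to an ideal instanton.
\end{lem}

\begin{proof}
We use the usual compactness argument in dimension four~\cite{U,Se}, \cite[Section~4.4]{DK}. Away from finitely many points $y_j$, a subsequence converges weakly in $W^{1,2}$ in local Coulomb gauges with small $L^4$ norm. The convergence is strong, by the elliptic estimate for $d^*\oplus d^+$ and because $(f_i)_+\to0$. The limit is anti-self-dual and extends to $S^4$. By the Chern--Weil formula the energy lost at $y_j$ lies in $8\pi^2\mathbb N$.

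It remains to treat the radial gauge. Integrating $\partial_r(ra_i)=r\,\imath_{\partial_r}f_i$ shows that $a_i$ is bounded in $L^2_{loc}(\R^4\setminus0)$. So the transformations to the Coulomb gauges are locally bounded in $W^{1,2}$, and we may assume that they converge almost everywhere. Hence $f_i$, in the radial gauge, converges in $L^2_{loc}$ away from $0$ and the $y_j$. By Cauchy--Schwarz, the curvature in $B_s(y_j)$ contributes $O(s^{1/2})$ to $a_i$ in $L^2_{loc}(\R^4\setminus0)$. Thus $a_i$ converges there to a form $a$, with $a(\partial_r)=0$ and $a=O(r^{-3})$ at infinity.

This form represents the limiting instanton. The gauge transformation relating it to a form~\eqref{Eq_Radial} is constant along rays and has derivative $O(r^{-3})$. It is therefore constant, that is, a change of framing.
\end{proof}

On a set $\{m\le C\}$ the energy near infinity is uniformly small, so $|F_a|\le C'r^{-4}$ there. By the lemma this set is compact, and $m,z$ are continuous on it.

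By \emph{test functions} on $\bar\cM_k$ we mean $\int\langle a,\zeta\rangle$ and $\int\varphi\,d\nu$, where $\zeta$ and $\varphi$ are smooth with compact support in $\R^4\setminus0$ and $\R^4$ respectively. They are continuous and separate points. On each stratum they are smooth and separate tangent vectors. The function $m$ is smooth on each stratum as well.

\paragraph{The equation.} Let $N\to X$ be as in Section~\ref{Sub_Model} and let $P\to X$ be a $G$-bundle with a connection. The group $SO(4)\times G$ acts on $\bar\cM_k$, which gives an associated bundle $\bar{\mathbb M}_k\to X$ with a connection. A smooth section $u$ with values in one stratum is a \emph{harmonic spinor} if $\cC\nabla u=0$. For the stratum $\cM_k$ this is the notion used in~\cite{H1,DS,W1}.

\begin{defn}\label{Defn_Weak}
A measurable section $u=(a,\nu)$ of $\bar{\mathbb M}_k$ with $m(u)$ bounded is a \emph{weak harmonic spinor} if there are $e\in L^2(X)$ and measurable families of linear maps
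\[
\xi_x\colon T_xX\to L^2(N_x;N_x^*\otimes ad\,P_x),\qquad V_x\colon T_xX\to L^2(\nu_x;N_x)
\]
of norm at most $e(x)$ with the following property. Put $b(v)=\int_r^\infty\xi(v)(\partial_r)\,dr$. Then for all vector fields $v$ on $X$,
\begin{gather}
\nabla_va=\xi(v)+d_ab(v),\qquad\nabla_v\nu+\operatorname{div}\bigl(V(v)\nu\bigr)=0,\label{Eq_H1}\\
\cC\xi=0,\qquad\cC V=0,\label{Eq_H2}\\
\Delta m(u)\ge ce^2-C .\label{Eq_H3}
\end{gather}
The two equations~\eqref{Eq_H1} hold as distributions on $N\setminus X$ and $N$ respectively, and~\eqref{Eq_H3} holds as distributions on $X$.
\end{defn}

The form $\xi$ is the $(1,1)$-part of the curvature of the connection $a+b$. So the equations for $a$ are the formal limiting equations $F^{0,2}_+=0$, $(F^{1,1})^+=0$ of~\cite{H1}. The equations for $\nu$ govern the point instantons, and~\eqref{Eq_H3} replaces the Weitzenb\"ock formula.

\section{Bubbling Spin(7)-instantons and harmonic spinors}\label{Sect_Main}

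Let $X\subset W$ and $\Phi_i\to\Phi$ be as in Section~\ref{Sub_Cayley}. The manifold $W$ may be just a neighbourhood of $X$.

\begin{defn}\label{Defn_Bubble}
A sequence of smooth $\Phi_i$-instantons $A_i$ on $G$-bundles over $W$ \emph{bubbles along $X$} if:
\begin{itemize}
\item[(A)] $\|F_{A_i}\|_{L^2}$ is bounded;
\item[(B)] under suitable bundle isomorphisms over $W\setminus X$, the $A_i$ converge in $C^\infty_{loc}(W\setminus X)$ to a smooth connection $A_\infty$ on a bundle over $W$;
\item[(C)] the supremum of $|F_{A_i}|$ over every neighbourhood of $X$ tends to infinity.
\end{itemize}
\end{defn}

Fix such a sequence. We form $\bar{\mathbb M}_k$ using the restriction $(P,A_X)$ of $A_\infty$ to $X$.

We need the monotonicity formula and the small energy estimate. They hold without closedness of the Cayley form~\cite[Section~2]{CW} and give, for small balls near $X$ and some $\delta_0>0$,
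\begin{gather}
\int_{B_s(p)}|F_{A_i}|^2\le Cs^4,\label{Eq_Mon}\\
\int_{B_s(p)}|F|^2\le\delta_0s^4\quad\Longrightarrow\quad|F(p)|^2\le Cs^{-8}\int_{B_s(p)}|F|^2 .\label{Eq_Small}
\end{gather}
The second statement applies to any instanton.

\subsection{The neck region}

In dimension four, estimates of the following kind are classical; see~\cite[Section~7.3]{DK} and~\cite{Ra}.

\begin{prop}\label{Prop_Neck}
There is $\delta>0$ such that the following holds for all small $r_0$ and all $(\Phi',X')$ smoothly close to $(\Phi,X)$. Let $r$ be the distance to $X'$ and $0<\e<r_0$. If a $\Phi'$-instanton satisfies $r^2|F|\le\delta$ on $\{\e\le r\le r_0\}$, then on this set
\[
|F|\le r_0^{-2}+\e^2r^{-4}.
\]
\end{prop}

\begin{proof}
Rescale so that $r_0=1$. In Fermi coordinates $(x,y)$ with $|x|,|y|\le1$, the coefficients of $\Phi'$ then have Lipschitz constant $\kappa$, which is as small as we wish. Put
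\[
w=1+\e^2r^{-4},\qquad M=\sup_{\e\le r\le1}|F|/w .
\]
Since $r^2w\ge2\e$, we have $M\e\le\delta$. We claim that
\begin{equation}\label{Eq_Boot}
M\le C\bigl(\delta+\sqrt{\delta M}+\kappa M+M^2\bigr).
\end{equation}
For small $\kappa$ this gives $M\le C_1(\delta+M^2)$ with $C_1\ge1$. The same holds with $\e$ replaced by any $\e'\in[\e,1]$. The number $M$ depends continuously on $\e'$ and is at most $\delta$ for $\e'=1$. Hence $M\le2C_1\delta\le1$ if $\delta$ is small, which is the proposition.

To prove~\eqref{Eq_Boot} we estimate $|F|/w$ at a point $p$ with $x(p)=0$ and $r(p)=\ell$. We may assume $8\e\le\ell\le1/8$, because otherwise $|F|/w\le64\delta$ at $p$.

\emph{Step 1: a gauge.} Let $s=\sqrt\e$. On $\{|x|\le1,\ r=s\}=B^4\times S^3$ we have $|F|\le2M$. Take the radial gauge on $B^4\times\{\text{north pole}\}$ and transport it along one meridian to the south pole. Extend both frames along meridians to overlapping caps.

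In each of the two trivializations, the components of the connection along $S^3$ are $O(Ms)$ and those along $B^4$ are $O(M(|x|+s))$. The derivatives of the transition function $g$ obey the same bounds. As $g=1$ on the chosen meridian, $|g-1|\le CMs^2\le C\delta$. Cutting off $\log g$, we glue the two trivializations without changing these bounds.

Extend the result along the rays in $y$, and let $\alpha$ be the connection form. Its $dx$- and $dy$-components satisfy $|\partial_r\alpha_x|\le C|F|$ and $|\partial_r(r\alpha_y)|\le Cr|F|$. Integrating from $r=s$ we get
\begin{equation}\label{Eq_Alpha}
|\alpha|\le CM(|x|+rw)\ \text{ for }\e\le r\le1,\qquad
|\alpha|\le C\sqrt{\delta M}\,\e^{-1}\ \text{ for }\e\le r\le2\e .
\end{equation}
For the second bound we used $M\e\le\delta$ and the estimate $|F|\le(\delta r^{-2}Mw)^{1/2}\le C\sqrt{\delta M}\,\e r^{-3}$ for $r\le s$.

\emph{Step 2: a linear estimate.} In the rest of this proof, $+$ refers to the constant form $\Phi'(p)$. Let $\om$ be a closed 2-form on $B=B_{1/2}(p)$, and let $\mathsf d$ be the distance to $p$. Then
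\begin{equation}\label{Eq_Lin}
\ell^{-4}\|\om\|_{L^2(B_{\ell/8}(p))}\le C\Bigl(\sup_{B_{\ell/4}(p)}|\om^+|+\int_{B\setminus B_{\ell/4}(p)}\mathsf d^{-8}|\om^+|+\|\om\|_{L^1(B)}\Bigr).
\end{equation}
Indeed, $\om-4\om^+=-*(\Phi'(p)\wedge\om)$ is coclosed, so $(dd^*+d^*d)\om=4dd^*\om^+$. The operator $K=4(dd^*+d^*d)^{-1}dd^*$ on $\R^8$ is bounded on $L^2$, and its kernel is homogeneous of degree $-8$ away from the origin. Thus $K(1_B\om^+)$ is controlled by the first two terms. The difference $\om-K(1_B\om^+)$ is harmonic on $B$. Pairing it with translates of a fixed smooth radial bump function bounds it on $B_{1/8}(p)$ by $C\|\om\|_{L^1(B)}$.

\emph{Step 3.} Let $\chi$ be a cut-off function equal to $0$ for $r\le\e$ and to $1$ for $r\ge2\e$. Apply~\eqref{Eq_Lin} to
\[
\om=d(\chi\alpha)=\chi F-\chi\,\alpha\wedge\alpha+d\chi\wedge\alpha .
\]
By~\eqref{Eq_Alpha} and $|F|\le\delta r^{-2}$ we have $\|\om\|_{L^1}\le C(\delta+M^2+\sqrt{\delta M})$. The form $\om$ vanishes for $r\le\e$, and for $r\ge\e$ the instanton equation gives
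\[
|\om^+|\le C\Bigl(\kappa M\,\mathsf d\,w+M^2\bigl(|x|^2+r^2+\e^4r^{-6}\bigr)+\sqrt{\delta M}\,\e^{-2}1_{\{r\le2\e\}}\Bigr).
\]
On $B_{\ell/4}(p)$ this is at most $C(\kappa M+M^2)w(p)$, since $r^2w\le2$. The same bound holds there for $\om-F$.

Outside that ball $\mathsf d$ is comparable with $|x|+r+\ell$. Integrating first in $x$, we find that the three summands contribute to the integral in~\eqref{Eq_Lin} at most a constant times
\[
\kappa M\bigl(1+\e^2\ell^{-3}\log(\ell/\e)\bigr),\qquad M^2(1+\e^2\ell^{-4}),\qquad\sqrt{\delta M}\,\e^2\ell^{-4}.
\]
Also $\e^2\ell^{-3}\log(\ell/\e)\le C(\e^2\ell^{-4})^{3/4}\le Cw(p)$. So $\ell^{-4}\|F\|_{L^2(B_{\ell/8}(p))}$ is bounded by $w(p)$ times the right hand side of~\eqref{Eq_Boot}. For small $\delta$, estimate~\eqref{Eq_Small} applies on this ball and gives the same bound for $|F(p)|$.
\end{proof}

Fix $\delta$, and then $r_0$ so small that $r^2|F_{A_\infty}|\le\delta/2$ within distance $2r_0$ of $X$. With $r$ the distance to $X_i(v)$, define the \emph{height}
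\[
H_i(v)=\max\bigl\{r(p)\ :\ r(p)\le r_0,\ \ r(p)^2|F_{A_i}(p)|\ge\delta\bigr\}.
\]
For large $i$ and small $v$ this set is nonempty; otherwise Proposition~\ref{Prop_Neck} with $\e\to0$ would contradict~(C). As $A_i$ is smooth, $H_i$ has a positive lower bound depending on $i$ but not on $v$. By~(B), $H_i(v_i)\to0$ whenever $v_i\to0$.

We call a sequence $(v_i,\e_i)\to(0,0)$ \emph{admissible} if
\[
H_i(v_i)+\sup|t_i(v_i)|\le\e_i .
\]

\subsection{The adiabatic limit}\label{Sub_Limit}

Fix an admissible sequence, and write $\e=\e_i$, $F=F_{A_i}$ and $N_i=\{r\le2\sqrt\e\}$. Let $\chi$ be a radial cut-off function supported in $N_i$, equal to $1$ for $r\le\sqrt\e$, with $|d\chi|\le C\e^{-1/2}$. Proposition~\ref{Prop_Neck} gives
\begin{equation}\label{Eq_Decay}
|F|\le C\e^2r^{-4}\ \text{ for }\e\le r\le2\sqrt\e,\qquad|F|\le C\ \text{ for }\sqrt\e\le r\le r_0 .
\end{equation}
Using~\eqref{Eq_Mon} for $r\le\e$ and~\eqref{Eq_Decay} for $r\ge\e$, we obtain
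\begin{equation}\label{Eq_Morrey}
\int_{N_i\cap\rho^{-1}(B_s(x))}(r+\e)^2|F|^2\le C\e^2s^4\qquad(x\in X,\ s\ge\e).
\end{equation}
Now apply~\eqref{Eq_Virial} with $\psi=1$, together with~\eqref{Eq_Err1}. The region $\sqrt\e\le r\le2\sqrt\e$ has volume $O(\e^2)$ and bounded curvature. This proves the first of the following estimates, and the second then follows from~\eqref{Eq_Err2}:
\begin{equation}\label{Eq_Tilt}
\int_{N_i}T\le C\e^2,\qquad\int_{N_i}|(F+\imath_{t_i}f)^+|^2=o(\e^2).
\end{equation}

Next we fix the framing. Radial transport from $X$ identifies the bundle of $A_\infty$ with $\rho^*P$, and then $A_\infty-\rho^*A_X=O(r)$. Use~(B) to identify the bundle of $A_i$ with $\rho^*P$ over $\{r=r_0\}$, and extend inwards by radial transport for $A_i$. On $\{0<r\le r_0\}$ we can then write
\[
A_i=\rho^*A_X+a_i+b_i,
\]
with $a_i$ of type $(0,1)$, $b_i$ of type $(1,0)$ and $a_i(\partial_r)=0$. For fixed $s$ we have $|a_i|+|b_i|\le Cs+o(1)$ on $\{r=s\}$. Integrate the second bound in~\eqref{Eq_Decay} inwards from there. Since $s$ is arbitrary,
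\begin{equation}\label{Eq_Frame}
\sup_{r=2\sqrt\e}\bigl(r|a_i|+|b_i|\bigr)\to0 .
\end{equation}

Finally, pull back by $y\mapsto\e y$, so that $N_i$ becomes $\{r\le R_i\}$ with $R_i=2\e^{-1/2}$. From now on $a_i,b_i$ denote the pulled back forms, and $f_i,\xi_i$ the $(0,2)$- and $(1,1)$-parts of the pulled back curvature. They are measured in the model metric of $N$. Statement~\eqref{Eq_Frame} is unchanged at $r=R_i$, while~\eqref{Eq_Decay} and~\eqref{Eq_Tilt} give, on $\{r\le R_i\}$,
\begin{equation}\label{Eq_Scaled}
\begin{gathered}
\|f_i\|_{L^2}+\|\xi_i\|_{L^2}\le C,\qquad|f_i|\le Cr^{-4}\ \text{ for }r\ge1,\\
\|(f_i)_+\|_{L^2}\le C\e_i,\qquad\|\cC(\xi_i+\imath_{t_i/\e_i}f_i)\|_{L^2}\to0 .
\end{gathered}
\end{equation}

\begin{prop}\label{Prop_Limit}
Along a subsequence, $(a_i,|f_i|^2dy)$ converges on almost every fibre to a weak harmonic spinor $u$ of some charge $k\ge1$. Moreover, $\sup|t_i|=o(\e_i)$, the centre $z$ of $u$ lies in $\ker D$, and
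\begin{equation}\label{Eq_Energy}
|F_{A_i}|^2\vol\rightharpoonup|F_{A_\infty}|^2\vol+8\pi^2k\,\vol_X .
\end{equation}
\end{prop}

\begin{proof}
We pass to subsequences freely.

\emph{Step 1: the measures.} Put $\varrho_i=|(f_i)_-|^2-|(f_i)_+|^2$ and define vertical vector fields $j_i(v)$ by
\[
\langle j_i(v),w\rangle=-2\bigl\langle\xi_i(v),\imath_w((f_i)_--(f_i)_+)\bigr\rangle .
\]
The Bianchi identity gives
\begin{equation}\label{Eq_Cont}
\nabla_v\varrho_i+\operatorname{div}j_i(v)=0 .
\end{equation}
Since $j_i$ is bounded in $L^1$, for $\varphi\in C_c^\infty(N)$ the fibre integrals of $\varphi\varrho_i$ are bounded in $W^{1,1}(X)$. Apply Rellich's theorem to a countable dense family of $\varphi$ and use~\eqref{Eq_Scaled}. For almost every $x$ we get $\|(f_i)_+\|_{L^2(N_x)}\to0$ and $|f_i|^2dy\rightharpoonup\nu_x$, where $\nu_x\le Cr^{-8}dy$ for $r>1$. The fibre integrals of $\varphi|f_i|^2$ converge also in $L^1(X)$. By the decay of $f_i$ the same is true for $\varphi=1$ and $\varphi=r^2$.

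Let $e$ be the weak limit in $L^2(X)$ of $\|\xi_i\|_{L^2(N_x)}$, and let $j$ be the weak limit of the measures $j_i$. Since $|j_i|\le C|\xi_i||f_i|$, for compactly supported test sections $\varphi$ we have
\[
\Bigl|\int\langle\varphi,dj\rangle\Bigr|\le C\int_Xe(x)\,\|\varphi\|_{L^2(\nu_x)} .
\]
Hence $j=V\nu$ with $\|V_x\|\le Ce(x)$, and~\eqref{Eq_Cont} passes to the limit. Because $\nu$ decays, the limiting equation can be tested against $1$ and $y$. In particular the mass of $\nu_x$ is constant, and so its second moment is bounded.

\emph{Step 2: the connections.} We have
\begin{equation}\label{Eq_ai}
\nabla_va_i=\xi_i(v)+d_{a_i}b_i(v),\qquad b_i(v)=\int_r^{R_i}\xi_i(v)(\partial_r)\,dr+o(1).
\end{equation}
On a fixed compact annulus in $N_x\setminus0$, the $L^2$ norms of $a_i$ and $b_i$ are at most $C(1+\|f_i\|_{L^2(N_x)})$ and $C(1+\|\xi_i\|_{L^2(N_x)})$ respectively. So for test forms $\zeta$ on $N\setminus X$ the fibre integrals of $\langle a_i,\zeta\rangle$ are bounded in $W^{1,1}(X)$. We may assume that they converge almost everywhere for a countable dense family of $\zeta$.

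By Lemma~\ref{Lem_Fibre}, for almost every $x$ each subsequence of $(a_i,|f_i|^2dy)|_{N_x}$ subconverges to an ideal instanton. The limits just found determine that ideal instanton. Hence the whole sequence converges to some $u(x)=(a_x,\nu_x)$, whose charge $k$ is constant.

By dominated convergence, with the $L^1$-convergent majorant $C(1+\|f_i\|^2_{L^2(N_x)})$, we get $a_i\to a$ strongly in $L^2_{loc}(N\setminus X)$. Also $\xi_i\rightharpoonup\xi$ with $\|\xi_x\|\le e(x)$, and $b_i\rightharpoonup b=\int_r^\infty\xi(\partial_r)\,dr$. Thus~\eqref{Eq_ai} passes to the limit, which proves~\eqref{Eq_H1}.

Step~1, \eqref{Eq_Decay} and~\eqref{Eq_Tilt} give~\eqref{Eq_Energy}. If $k$ were zero, then~\eqref{Eq_Energy} and~\eqref{Eq_Small} would bound the curvatures near $X$, contrary to~(C).

\emph{Step 3: the Dirac equation.} By~\eqref{Eq_Kur} we may assume $\cC t_i/\e_i\to\tau\in(\operatorname{im}D)^\perp$. An anti-self-dual form $f$, viewed as an endomorphism, commutes with the $I_j$ and satisfies $2\langle\imath_vf,\imath_wf\rangle=|f|^2\langle v,w\rangle$. Therefore~\eqref{Eq_Scaled} gives
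\[
\cC j_i-|f_i|^2\,\cC t_i/\e_i\to0\quad\text{in }L^1,
\]
that is, $\cC V=\tau$. Testing the continuity equation against $y$ gives $8\pi^2k\nabla z=\int V\,d\nu$. So $Dz=\tau$, which forces $\tau=0$ and $z\in\ker D$. Since $|t_i|\le C|\cC t_i|$, we get $\sup|t_i|=o(\e_i)$, and~\eqref{Eq_H2} follows.

\emph{Step 4: the inequality.} By~\eqref{Eq_Tilt} we now know that $\|F^+\|_{L^2(N_i)}=o(\e)$. Use~\eqref{Eq_Virial} with $0\le\psi\in C^\infty(X)$, and divide by $\e^2$. Here $\langle S,\nabla^2\psi\rangle=|F|^2\Delta\psi+O(T)$, so the first term on the right tends to $\int m(u)\Delta\psi$. The terms containing $F^+$ tend to zero, and so do those containing $d\psi$, since $r\le2\sqrt\e$. The remaining terms are at most $C\int_X\psi$ in the limit, and the same is true of $\e^{-2}\int_{N_i}(1-\chi)\psi T$. By weak lower semicontinuity,
\[
c\int\psi e^2\le\int m(u)\Delta\psi+C\int\psi .
\]
This is~\eqref{Eq_H3}. It remains to multiply $e$ by a constant so that $\|V_x\|\le e(x)$.
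\end{proof}

\subsection{The limit does not vanish}

\begin{prop}\label{Prop_Height}
If the limit in Proposition~\ref{Prop_Limit} satisfies $m(u)=0$ almost everywhere, then $H_i(v_i)=o(\e_i)$.
\end{prop}

\begin{proof}
We work before the dilation. The hypothesis says that $\int\chi r^2|F|^2=o(\e^2)$. Let $p$ realize $H=H_i(v_i)\le\e$. As $H^2|F(p)|\ge\delta$, estimate~\eqref{Eq_Small} gives
\begin{equation}\label{Eq_Lower}
\int_{B_{H/2}(p)}r^2|F|^2\ge cH^6 .
\end{equation}
Put $\mathsf d^2=\operatorname{dist}(x,\rho(p))^2+r^2$, $q=\mathsf d^2+\e^2$ and $Y=\frac12\nabla q$. Then $|Y|=\mathsf d$ and $\nabla Y=\mathrm{id}+O(\mathsf d^2)$. Since $\operatorname{tr}S=4|F|^2$ and $S(Y,Y)\le\mathsf d^2|F|^2$,
\[
\langle S,\nabla^2q^{-1}\rangle\le\bigl(-8\e^2q^{-3}+Cq^{-1}\bigr)|F|^2 .
\]
Fix a small $s>0$ and a cut-off function $\phi$ equal to $1$ for $\mathsf d\le s$ and to $0$ for $\mathsf d\ge2s$. Apply~\eqref{Eq_Virial} with $\psi=\phi/q$ and discard the left hand side. We have $|d\psi|\le Cq^{-3/2}$, $|\nabla^2\psi|\le Cq^{-2}$ and $r\le q^{1/2}$. With~\eqref{Eq_Err1} and~\eqref{Eq_Decay} we obtain
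\[
\e^2\!\int\chi\phi\,\frac{r^2|F|^2}{q^3}\le C_s\!\int\chi r^2|F|^2+C\!\int_{\mathsf d\le2s}\!\chi\,\frac{(r+\e)^2|F|^2}{q^{3/2}}+C\!\int_{\mathsf d\le2s,\ \sqrt\e\le r\le2\sqrt\e}\frac1q .
\]
Only the first constant depends on $s$, and the first term is $o(\e^2)$. Summing~\eqref{Eq_Morrey} over dyadic values of $q^{1/2}$ bounds the second by $Cs\e^2$. The third is at most $Cs^2\e^2$. By~\eqref{Eq_Lower} the left hand side is at least $c\e^{-4}H^6$. Hence $\limsup(H/\e)^6\le Cs$ for every small $s$.
\end{proof}

\begin{thm}\label{Thm_Main}
Let $\Phi_i\to\Phi$ be smoothly convergent $Spin(7)$-structures on $W$. Let $X$ be a closed connected embedded $\Phi$-Cayley submanifold at whose points $d\Phi=0$, and let the $\Phi_i$-instantons $A_i$ bubble along $X$ in the sense of Definition~\ref{Defn_Bubble}. After passing to a subsequence, there are an integer $k\ge1$, submanifolds $X_i$ converging smoothly to $X$, and numbers $\e_i\to0$ with the following properties.
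\begin{itemize}
\item[(i)] The energy measures converge as in~\eqref{Eq_Energy}.
\item[(ii)] For almost every $x\in X$, the restrictions of $A_i$ to the normal discs of $X_i$ at $x$, dilated by $1/\e_i$ and framed as in Section~\ref{Sub_Limit}, converge to an ideal instanton $u(x)$ of charge~$k$.
\item[(iii)] The section $u$ of $\bar{\mathbb M}_k$ is a weak harmonic spinor. It is centred, and it is nonzero on a set of positive measure.
\end{itemize}
\end{thm}

\begin{proof}
Put $\lambda_i(v)=H_i(v)+\sup|t_i(v)|$ and $\gamma_i=\lambda_i(0)^{1/2}\to0$. The function $\lambda_i(v)/(\gamma_i-|v|)$ on $\{|v|<\gamma_i\}$ has a positive infimum, which is at most $\gamma_i$. Choose $v_i'$ at which the function is at most twice its infimum, and set $\e_i'=\lambda_i(v_i')$. Then $(v_i',\e_i')$ is admissible and $\e_i'\le2\gamma_i(\gamma_i-|v_i'|)$.

Let $z\in\ker D$ be the centre of the limit given by Proposition~\ref{Prop_Limit}, and put $v_i=v_i'+\e_i'z$. Since $(\gamma_i-|v_i|)/(\gamma_i-|v_i'|)\to1$, the choice of $v_i'$ gives
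\begin{equation}\label{Eq_Opt}
\lambda_i(v_i)\ge\e_i'/3\quad\text{for large }i .
\end{equation}

We claim that $(v_i,\e_i)$ is admissible for $\e_i=K\e_i'$, where $K$ is a large constant. Smooth dependence on $v$ gives $|t_i(v_i)|\le C\e_i'$ and shows that $X_i(v_i)$ and $X_i(v_i')$ are at distance $O(\e_i')$. Suppose $H=H_i(v_i)\ge K\e_i'/2$. At a point realizing $H$, Proposition~\ref{Prop_Neck} for $X_i(v_i')$ would give $\delta\le H^2r_0^{-2}+CK^{-2}$. This is impossible for large $K$ and $i$, because $H\to0$. The claim follows.

Apply Proposition~\ref{Prop_Limit} to $(v_i,\e_i)$, and let $u$ be the limit. By~\eqref{Eq_Kur}, the change between the two systems of dilated coordinates converges locally uniformly to $(x,y)\mapsto(x,(y-z(x))/K)$. In either system the limiting measure is the weak limit of the energy measures of $A_i$. Hence $u$ is centred.

Finally, $\sup|t_i(v_i)|=o(\e_i)$, so~\eqref{Eq_Opt} gives $H_i(v_i)\ge\e_i/(4K)$ for large $i$. By Proposition~\ref{Prop_Height}, $m(u)$ does not vanish almost everywhere.
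\end{proof}

\begin{rem}
On a spinor bundle with $\Phi_i=\Om$, the map $y\mapsto\e y$ pulls $\Om$ back to the form $\Om_{\e^2}$ of~\cite{H1}. So Theorem~\ref{Thm_Main} shows that, for bubbling sequences, the formal limit of the perturbed Taubes--Pidstrygach equations is attained after recentring.
\end{rem}

\section{Regularity of weak harmonic spinors}\label{Sect_Reg}

In this section $u$ is any weak harmonic spinor. By~\eqref{Eq_H1} and~\eqref{Eq_Hardy}, in a local trivialization $\phi\circ u\in W^{1,2}$ for every test function $\phi$. Testing~\eqref{Eq_H1} against cut-offs of $r^2$ gives $|d\,m(u)|\le C\,m(u)^{1/2}e$.

\begin{lem}\label{Lem_AE}
Let $\cS$ be a stratum. Almost everywhere on $u^{-1}(\cS)$, the section $u$ has an approximate covariant derivative tangent to $\cS$, and $\cC\nabla u=0$, $|\nabla u|\le Ce$.
\end{lem}

\begin{proof}
Test functions provide charts on $\cS$, and Sobolev functions are approximately differentiable almost everywhere. So $\nabla_vu=(h,\dot y_1,\dots,\dot y_n)$ exists almost everywhere on $u^{-1}(\cS)$, and the chain rule holds there for $m$ and for a countable dense family of test functions. We compare it with~\eqref{Eq_H1}.

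The first equation gives $\xi(v)-h=d_a(\beta-b(v))$ on $N_x\setminus0$, where $(\beta-b(v))/r\in L^2$ by~\eqref{Eq_Hardy}. Integrating by parts, with cut-offs at $0$ and $\infty$, shows that this form is orthogonal to $T_a\cM_l$. Thus $h$ is the orthogonal projection of $\xi(v)$ to $T_a\cM_l$. This projection commutes with the $I_j$.

The second equation gives
\[
\int d\varphi(V(v))\,d\nu=\int\varphi\,\dot\varrho\,dy+8\pi^2\sum k_j\,d\varphi(\dot y_j),
\]
where $\dot\varrho$ is the smooth variation of $|F_a|^2$. Take $\varphi=s\varphi_0((y-y_j)/s)$ and let $s\to0$. We find $\dot y_j=V(v)(y_j)$. The lemma now follows from~\eqref{Eq_H2} and the bounds on $\xi$ and $V$.
\end{proof}

Suppose $m(u)\le M$ on a small ball $B_s(x_0)$, with $M>0$. Choose normal coordinates and radial trivializations. Dilate the ball by $1/s$ and the fibres by $M^{-1/2}$, and replace $e$ by $sM^{-1/2}e$. We call the resulting map $u\colon B_1\to\{m\le1\}$ a \emph{rescaling} with parameter $\sigma=s(1+M^{-1/2})$. The connection forms, and the first derivatives of the metric and of the $J_j$, are then $O(\sigma)$. Moreover,
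\begin{equation}\label{Eq_Resc}
|d(\phi\circ u)|\le C_\phi(e+\sigma),\qquad|d\,m(u)|\le Ce,\qquad\Delta m(u)\ge ce^2-C\sigma^2 .
\end{equation}

The next lemma is proved by a Campanato iteration. It uses the divergence structure of the Fueter equation, which was exploited for compact smooth targets in~\cite{BT}.

\begin{lem}\label{Lem_Eps}
Let $\cR\subset\bar\cM_k$ be a closed union of strata, $\cS$ a stratum which is open in $\cR$, and $\cK\subset\cS\cap\{m\le1\}$ a compact set. There is $\eta>0$ with the following property. Suppose a rescaling of $u$ takes values in $\cR$ almost everywhere, takes values in $\cK$ on at least half of $B_1$, and satisfies $\int_{B_1}e^2+\sigma\le\eta$. Then on $B_{1/2}$ it agrees almost everywhere with a smooth harmonic spinor with values in $\cS$.
\end{lem}

\begin{proof}
The set $\cR'=\cR\cap\{m\le2\}$ is compact. Hence finitely many test functions give a map $\Theta\colon\cR'\to\R^L$ which embeds a neighbourhood of $\cK$ in $\cS$ and keeps the rest of $\cR'$ at a positive distance from $\Theta(\cK)$. Put
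\[
U=\Theta\circ u,\qquad E(x,s)=s^{-2}\int_{B_s(x)}e^2+\sigma s .
\]
We claim that, if $E=E(x,s)$ is small and the mean of $U$ over $B_s(x)$ is close to $\Theta(\cK)$, then
\begin{equation}\label{Eq_Iter}
E(x,\theta s)\le C(\theta E+\theta^{-4}E^2)\qquad(0<\theta\le1/4).
\end{equation}
By scaling take $B_s(x)=B_1$, and freeze the metric and the $J_j$ at its centre.

For $q\in\cS$ near $\cK$ put $\mathcal E_q=(|U-\Theta(q)|+\sigma)e+\sigma$. Let $w$ be the orthogonal projection of $U-\Theta(q)$ to $d\Theta(T_q\cS)\cong T_q\cS$. Choose linear functions $\ell_j$ on $\R^L$, of bounded norm, with $d(\ell_j\circ\Theta)=dm\circ I_j$ at $q$. Then almost everywhere
\begin{gather}
|U-\Theta(q)-w|\le C|U-\Theta(q)|^2,\qquad\Bigl|dw-\sum I_j(q)\,dw\,J_j\Bigr|\le C\mathcal E_q,\label{Eq_w}\\
\Bigl|d\,m(u)-\sum d(\ell_j\circ U)\,J_j\Bigr|\le C\mathcal E_q .\label{Eq_m}
\end{gather}
Where $u$ is near $q$ these follow from Lemma~\ref{Lem_AE}, which says that $\nabla u=\sum I_j\nabla u\,J_j$. Elsewhere $|U-\Theta(q)|\ge c$, and they follow from~\eqref{Eq_Resc}.

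By the Sobolev--Poincar\'e inequality we can choose $q$ with $\|U-\Theta(q)\|_{L^4}\le CE^{1/2}$. Then $\|\mathcal E_q\|_{L^{4/3}}\le CE$. The operator in~\eqref{Eq_w} is a constant coefficient Dirac operator, and convolution with its fundamental solution maps $L^{4/3}(\R^4)$ to $L^2(\R^4)$. Therefore
\[
U-\Theta(q)=w_0+w_1,\qquad\|w_0\|_{L^2}\le CE^{1/2},\quad\|w_1\|_{L^2}\le CE,
\]
with $w_0$ harmonic. Choose $q'\in\cR'$ with $\Theta(q')$ nearest to $\Theta(q)+w_0(0)$. Then $q'$ is near $\cK$ and
\[
\theta^{-4}\int_{B_{2\theta}}|U-\Theta(q')|^2\le C(\theta^2E+\theta^{-4}E^2).
\]

Test the last inequality in~\eqref{Eq_Resc} against $\chi^2$, where $\chi$ cuts off between $B_\theta$ and $B_{2\theta}$. The forms $d(\ell_j\circ U)J_j$ are divergence-free, because $J_j$ is constant and skew. So~\eqref{Eq_m} at $q'$ yields
\[
\int\chi^2e^2\le C\int\chi|d\chi|\,\mathcal E_{q'}+C\sigma^2\theta^4 .
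\]
By Cauchy--Schwarz,
\[
\theta^{-2}\int_{B_\theta}e^2\le C\theta^{-4}\int_{B_{2\theta}}|U-\Theta(q')|^2+C\sigma^2+C\theta\sigma .
\]
Since $\sigma\le E$, this proves~\eqref{Eq_Iter}.

Fix $\theta$ with $C\theta\le1/4$. For $x\in B_{3/4}$ we have $E(x,1/4)\le16\eta$, and the mean of $U$ over $B_{1/4}(x)$ lies within $C\eta^{1/2}$ of $\Theta(\cK)$. If $\eta$ is small, then $E$ is halved at each step and the means move by $O(\eta^{1/2})$ in total, so~\eqref{Eq_Iter} can be iterated indefinitely. By Morrey's lemma $U$ is H\"older continuous on $B_{1/2}$, with values near $\Theta(\cK)$. Thus $u$ is a H\"older continuous $W^{1,2}$ map to $\cS$ solving the quasilinear elliptic system $\cC\nabla u=0$. It is smooth by $L^p$ and Schauder estimates.
\end{proof}

\begin{thm}\label{Thm_Reg}
After a change on a null set, a weak harmonic spinor is a smooth harmonic spinor, with values in a single stratum, on each component of a dense open subset of $X$. If it is centred and nonzero on a set of positive measure, then it is nowhere zero on at least one such component.
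\end{thm}

\begin{proof}
Order the strata lexicographically by $(l,n)$, where $n$ is the number of distinct points $y_j$. In a limit this pair cannot increase, and if it stays the same then so does the stratum.

Given a nonempty open set $O\subset X$, choose a maximal stratum $\cS$ among those which $u|_O$ meets on a set of positive measure. The union $\cR$ of all strata whose pair is at most that of $\cS$ is closed, and $\cS$ is open in it. Fix $M>\sup m(u)$. Almost every point of $O\cap u^{-1}(\cS)$ is a Lebesgue point of $e^2$ and a density point of the preimage of some compact $SO(4)\times G$-invariant subset of $\cS$. Lemma~\ref{Lem_Eps} applies to small balls about such a point. This proves the first statement.

For the second take $O=X$. The lowest stratum is the one with $(l,n)=(0,1)$, and its only centred element is the vertex. So $\cS$ is a different stratum.
\end{proof}

\begin{thm}\label{Thm_One}
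Suppose $k=1$ in Theorem~\ref{Thm_Main}. There are a closed set $Z\ne X$ and $\alpha>0$ such that $u$ is a smooth harmonic spinor on $X\setminus Z$ with values in the centred part of $\cM_1$, and
\[
\int_{X\setminus Z}|\nabla u|^2<\infty,\qquad m(u)\le C\operatorname{dist}(\cdot,Z)^{2\alpha}.
\]
In particular $u$ has a continuous representative, whose zero set is $Z$.
\end{thm}

\begin{proof}
Let $X\setminus Z$ be the largest open set on which $u$ agrees almost everywhere with a smooth section with values in $\cM_1$. The integral is finite by Lemma~\ref{Lem_AE}. The only centred element of $\bar\cM_1\setminus\cM_1$ is the vertex, so $\cK=\{z=0,\ \frac12\le m\le1\}$ is a compact subset of $\cM_1$.

For $x_0\in Z$ let $M(s)$ be the essential supremum of $m(u)$ on $B_s(x_0)$. We claim that, for small $s$ and suitable constants $\kappa,K>0$ independent of $x_0$,
\begin{equation}\label{Eq_Osc}
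M(s/4)\le(1-\kappa)M(s)+Ks^2 .
\end{equation}
If this fails, rescale with $M=M(s)$. Then $\sigma\le s+K^{-1/2}$. The function $g=1-m(u)\ge0$ satisfies $\Delta g\le-ce^2+C\sigma^2$ and $\inf_{B_{1/4}}g\le\kappa$. The weak Harnack inequality gives $\int_{B_{3/4}}g\le C(\kappa+\sigma^2)$. Testing against a cut-off function gives the same bound for $\int_{B_{1/2}}e^2$. If $\kappa$, $s$ and $1/K$ are small, Lemma~\ref{Lem_Eps} applies on $B_{s/2}(x_0)$, contradicting $x_0\in Z$.

Iterating~\eqref{Eq_Osc} gives $M(s)\le Cs^{2\alpha}$, which is the required bound. In particular $m(u)=0$ almost everywhere on $Z$, so $Z\ne X$.
\end{proof}

For $G=SU(2)$ the centred part of $\cM_1$ is the flat cone $(\mathbb H\setminus0)/\pm1$. The associated bundle is $(\operatorname{Re}(\mathbb W^+\otimes\mathbb E)\setminus0)/\pm1$, where $\mathbb W^+$ is the locally defined spinor bundle and $\mathbb E$ is the rank two bundle of $P$. The equation $\cC\nabla u=0$ is the Dirac equation coupled to $A_X$~\cite{DS,W2}, and $m$ is a constant multiple of the squared norm.

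\begin{cor}\label{Cor_Z2}
If $SU(2)$-instantons bubble along $X$ with multiplicity one, then $X$ carries a nonzero $\mathbb Z/2$ harmonic spinor $\Psi$ with values in $\operatorname{Re}(\mathbb W^+\otimes\mathbb E)$. That is, $|\Psi|$ is H\"older continuous on $X$, and outside $Z=|\Psi|^{-1}(0)$ the spinor $\Psi$ is defined up to sign, smooth and harmonic, with $\nabla\Psi\in L^2$. The Hausdorff dimension of $Z$ is at most two.
\end{cor}

\begin{proof}
H\"older continuity follows from Theorem~\ref{Thm_One} and interior estimates on balls disjoint from $Z$. The dimension bound for the zero set of such a spinor is~\cite[Theorem~1.3]{Ta}.
\end{proof}

\begin{ex}
Suppose $X$ has positive scalar curvature and $A_X$ is anti-self-dual. The Lichnerowicz formula at a maximum of $|\Psi|$ shows that no such $\Psi$ exists. For instance, on the Bryant--Salamon manifold~\cite{BS}, $SU(2)$-instantons with a flat limit cannot bubble along $S^4$ with multiplicity one. No symmetry of the instantons is assumed.
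\end{ex}

\section{Concluding remarks}\label{Sect_Concl}

Let $\varphi_i\to\varphi$ be $G_2$-structures on $Y^7$. Let $Q$ be a closed connected associative submanifold at whose points $d\varphi$ and $d{*\varphi}$ vanish. A sequence of $G_2$-instantons bubbling along $Q$ pulls back to a sequence bubbling along $S^1\times Q\subset S^1\times Y$. In the proof of Theorem~\ref{Thm_Main} we may use only $S^1$-invariant $v$, since all constructions, and hence the centre $z$, are then invariant. So the limit is invariant, and Theorems~\ref{Thm_Main}, \ref{Thm_Reg} and~\ref{Thm_One} hold for $G_2$-instantons. Corollary~\ref{Cor_Z2} gives a nonzero $\mathbb Z/2$ harmonic spinor on $Q$, whose zero set has dimension at most one.

\medskip

We do not claim that $Z$ is empty. Li's example~\cite{L1} suggests that Fueter sections with zeros really do occur as limits. When $Z$ is empty, $u$ is a Fueter section of the kind from which the gluing theorems~\cite{W1,W2} start, under their additional unobstructedness assumptions.

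\medskip

Two questions are left open. For $k\ge2$ we have not shown that $u$ is continuous where it passes between strata, nor that the dense open set of Theorem~\ref{Thm_Reg} has full measure. Also, the smoothness of $X$ and of $A_\infty$ is used in an essential way in the neck, so singular Cayley cycles and non-removable singularities are not covered.

\end{document}
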